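# The quenched complexity of spherical spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the typical exponential number of deep local maxima of a mixed spherical spin glass with any number of species, without convexity assumptions. Above a threshold given by an explicit stability condition, the exponent is the Legendre transform of a mass-constrained Crisanti–Sommers formula. It can be strictly smaller than the exponent of the mean number. For every pure model of degree at least three, the two exponents agree at all energies below the ground state. This proves, on the exponential scale, the self-averaging prediction stated by Auffinger and Chen for pure bipartite models.

## 1. Introduction

### 1.1 The problem

Write $\mathbb R^N=\bigoplus_{s=1}^D\mathbb R^{N_s}$, with $N_s/N\to\lambda_s>0$. Put
$$\langle x,x'\rangle=(x^s\cdot x'^s/N_s)_{s\le D},\qquad S(r)=\{x:\langle x,x\rangle=r\},\qquad S=S(1).$$
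Products, functions and inequalities of vectors in $\mathbb R^D$ are coordinatewise, and such vectors act on $\mathbb R^N$ blockwise. A dot is a Euclidean inner product.

A *mixture* is a polynomial $\xi(a)=\sum_{p\ne0}\gamma_p^2a^p$ in $D$ variables. Its Hamiltonian is the centered Gaussian polynomial $H$ with $\mathbb EH(x)H(x')=N\xi(\langle x,x'\rangle)$. Linear terms (Gaussian external fields) are allowed. We assume throughout:

> The matrix $\Xi=\nabla^2\xi(1)$ is irreducible, and each variable occurs in a monomial of $\xi$ of total degree at least 3.

Among the polynomial bipartite models of Auffinger and Chen [AC], this excludes only multiples of $a_1a_2$, as they do.

Let $\mathcal M$ be the set of local maxima of $H$ on $S$. Counting minima is equivalent by symmetry. Set
$$\mathrm{Crt}_N(E)=\#\{x\in\mathcal M:H(x)\ge NE\},\qquad \mathcal Z_N(y)=\sum_{x\in\mathcal M}e^{yH(x)}.$$
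The *annealed* complexity is the growth rate of $\mathbb E\,\mathrm{Crt}_N(E)$. The *quenched* complexity is the growth rate of $\mathrm{Crt}_N(E)$ itself, and is the one that describes a typical landscape.

### 1.2 Previous work

The annealed complexity was computed for one species in [ABC, AB]. For bipartite models it was bounded in [AC] and computed by McKenna [McK].

Results on the typical count have come from second moments (see the survey [S3]).

- Subag [S1] proved concentration for one-species pure models at deep energies. Subag and Zeitouni [SZ] treated all energies for $p\ge32$.
- For mixtures, moments have been matched for nearly pure models [BSZ], at large prescribed radial derivative [BS], and at the ground state of 1RSB models [HS1].
- For pure bipartite models, Kivimae [K] matched the moments near the ground state when $p,q\ge97$.

This method can succeed only where the annealed answer is correct. For general mixtures, physicists predict a Legendre transform of the Parisi functional [Mon, ACGP, KK]. Boursier [B] studies this Legendre structure for Ising TAP states. To our knowledge, no positive quenched complexity different from the annealed one has been established for a spherical model.

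The free energy is now known for all multi-species spherical models, by Chen and Mourrat [CM] and Chen, Issa and Mourrat [CIM]. We use this as an input.

### 1.3 Results

Let $\chi$ be a mixture, $r\in[0,1]^D$, $\nu$ a finite measure on the box $[0,r]$, and $L\in(0,\infty)^D$. Define
$$\Delta_s(u)=L_s+\int(r_s-b_s\vee u)\,\nu(db),$$
$$Q_{\chi,r}(\nu,L)=\frac12\Big[\int(\chi(r)-\chi(b))\,\nu(db)+L\cdot\nabla\chi(r)+\sum_s\lambda_s\int_0^{r_s}\frac{du}{\Delta_s(u)}\Big].$$
This is the zero-temperature Crisanti–Sommers functional [CS, JT], in a convex form like that of [CIM]. The ground state energy is $E_*=\inf Q_{\xi,1}$ (Lemma 4). Our formula constrains the total mass of $\nu$:
$$P(y)=y\,\min\{Q_{\xi,1}(\nu,L):|\nu|\le y,\ L>0\}.$$

Call $L\ge0$ *stable* if $\operatorname{diag}(L)\,\Xi\operatorname{diag}(L)\preceq\operatorname{diag}(\lambda)$, and *strictly stable* if the inequality is strict. Both properties persist when coordinates of $L$ decrease. For $a\in[0,1)^D$, let $L(a,y)>0$ solve
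$$(\nabla\xi(1)-\nabla\xi(a))\,L\,(L+y(1-a))=\lambda(1-a).$$
Set
$$y_0=\inf\{y>0:L(a,y)\text{ is stable for all }a\in[0,1)^D\}.$$
For $y>y_0$, every $L(a,y)$ is strictly stable.

**Theorem 1.** *For every $y>y_0$, $N^{-1}\log\mathcal Z_N(y)\to P(y)$ in probability. The function $P$ is convex and $C^1$ on $(y_0,\infty)$. With $E_0=P'(y_0+)$, for every $E\in(E_0,E_*)$,*
$$\frac1N\log\mathrm{Crt}_N(E)\longrightarrow\Sigma(E):=\inf_{y>y_0}\{P(y)-yE\}>0\qquad\text{in probability.}$$

**Theorem 2.** *Let $\xi(a)=\prod_sa_s^{p_s}$ with all $p_s\ge1$ and $\sum p_s\ge3$, and let $\lambda$ be arbitrary. Then $E_0<E_*$. For every $E<E_*$, both $N^{-1}\log\mathrm{Crt}_N(E)$ (in probability) and $N^{-1}\log\mathbb E\,\mathrm{Crt}_N(E)$ converge to $\Sigma(E\vee E_0)$.*

*Explicitly, let $p_sL_s(L_s+y)=\lambda_s$. Then $y_0$ solves $\sum_sp_sL_s/(2L_s+y)=1$. As $y$ increases from $y_0$ until $\Sigma$ vanishes,*
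$$E=y+p\cdot L,\qquad \Sigma=\tfrac12\lambda\cdot\log(1+y/L)-\tfrac12yE.$$

**Proposition 3.**

1. *One has $y_0<\max\{1/|\gamma_p|:|p|\ge3,\ \gamma_p\ne0\}$.*
2. *For any mixture $\xi$, the interval $(E_0,E_*)$ of the model $\xi+\prod_sa_s^k$ is nonempty for large $k$.*
3. *For $D=1$, $\xi(a)=a^3+a^k$ and large $k$, there is $E\in(E_0,E_*)$ at which $\Sigma(E)$ is strictly smaller than the annealed complexity.*

For mixed models we do not treat $y\le y_0$. Some threshold is necessary, since $P(0+)=0$. We do not claim that $y_0$ is optimal for every mixture, and $(E_0,E_*)$ can be empty. All our results are on the exponential scale.

### 1.4 Method and conventions

We replace the count by a smooth integral. This integral splits into a ground state on a smaller sphere and a similar integral over a band, following Subag's TAP decomposition of the free energy [S2].

The upper bound comes from a maximum principle. Take the innermost band on which the formula is violated the most. Its Gibbs measure has zero overlap, so it gains more from a small external field than the formula permits. The use of a contact point is reminiscent of [Mou].

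For the lower bound we build maxima in a band around a ground state, in the spirit of Huang and Sellke [HS1]. A final perturbation turns them into true local maxima.

"Whp" means with probability tending to one. We silently replace $N_s/N$ by $\lambda_s$ and change dimensions by bounded amounts; this changes exponents by $o(N)$. The notation $o_\varepsilon(1)$ refers to $\varepsilon\to0$ after $N\to\infty$.

Each Hamiltonian $G$ is linear in a standard Gaussian vector $J$ of coefficients. Put
$$\|G\|=\max_{0\le k\le3}N^{k/2-1}\sup_{|z|\le2\sqrt N}\|\nabla^kG(z)\|_{\rm op}.$$
A standard net bound gives $\mathbb P(\|G\|>C+t)\le e^{-cNt^2}$.

For a mixture $\chi$ and $b\ge0$, define the *band mixture*
$$\chi^b(c)=\chi(b+c)-\chi(b)-\nabla\chi(b)\cdot c.$$
A subspace is *split* if it is a direct sum of subspaces of the $\mathbb R^{N_s}$. Suppose $G$ has mixture $\chi$, $V$ is split, and $z\in V\cap S(b)$. Then
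$$z'\mapsto G(z+z')-G(z)-\nabla G(z)\cdot z',\qquad z'\in V^\perp,\tag{1}$$
is a Hamiltonian with mixture $\chi^b$.

## 2. The variational problem

The functional $Q_{\chi,r}$ is convex in $(\nu,L)$. Define
$$\Gamma(b)=\chi(b)-\sum_s\lambda_s\int_0^{b_s}\frac{b_s-u}{\Delta_s(u)^2}\,du.$$
Then
$$\frac{\delta Q}{\delta\nu}(b)=\frac{\Gamma(r)-\Gamma(b)}2,\qquad \nabla_LQ=\frac{\nabla\Gamma(r)}2.\tag{2}$$
Mixtures are supermodular on $[0,\infty)^D$: $\chi(b\vee c)+\chi(b\wedge c)\ge\chi(b)+\chi(c)$. Hence $\Gamma$ is supermodular too.

For $\varepsilon\in[0,\infty)^D$, put
$$\mathrm{GS}(\chi,r)=\inf Q_{\chi,r},\qquad P_\varepsilon(\chi,r)=y\inf_{|\nu|\le y,\,L}\Big\{Q_{\chi,r}(\nu,L)+\tfrac12\lambda\cdot\varepsilon L\Big\}.$$
The function $P_\varepsilon$ is continuous in $\varepsilon$, $r$ and the coefficients of $\chi$. To see this, rescale the box to $[0,1]^D$. Imposing $L\le M$ then changes the infimum by at most $1/(2M)$, and the restricted infimum is continuous.

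**Lemma 4.** *If $G$ has mixture $\chi$, then $N^{-1}\max_{S(r)}G\to\mathrm{GS}(\chi,r)$ in mean and in probability, uniformly in $r\in[0,1]^D$.*

*Proof.* Take $r=1$ by scaling. We use the Crisanti–Sommers formula [CM, Theorem 1.1; CIM, Theorem 2.3]. With $\sigma$ the uniform probability on $S$, it states that $(\beta N)^{-1}\mathbb E\log\int e^{\beta G}d\sigma$ converges to
$$\inf_\nu\frac12\Big[\int(\chi(1)-\chi)\,d\nu+\sum_s\lambda_s\int_0^1\Big(\frac1{\Delta^0_s(u)}-\frac1{\beta(1-u)}\Big)du\Big].\tag{3}$$
Here $\Delta^0$ is $\Delta$ with $L=0$, and $\nu$ has mass $\beta$ and compact, totally ordered support in $[0,1)^D$. The ordering condition can be dropped, because monotone rearrangement preserves marginals and increases $\int\chi\,d\nu$.

Since $\Delta^0_s(u)\le\beta(1-u)$, adding $1/\beta$ to both denominators decreases the integrand. So (3) is at least $\inf Q-O(\log\beta/\beta)$.

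Conversely, given $(\nu,L)$, push $\nu$ forward by $b\mapsto b\wedge(1-L/\beta)$ and add mass $\beta-|\nu|$ at $1-L/\beta$. The functional in (3) then tends to $Q(\nu,L)$ as $\beta\to\infty$.

The bound on $\|G\|$ and Gaussian concentration give the passage to the maximum and the uniformity in $r$. ∎

**Lemma 5.** *For $0\le b\le r$,*
$$y\,\mathrm{GS}(\chi,b)+P_\varepsilon(\chi^b,r-b)\le P_\varepsilon(\chi,r).$$

*Proof.* Given $(\nu,L)$, let $\nu'$ and $\nu''$ be the images of $\nu$ under $c\mapsto c\wedge b$ and $c\mapsto c\vee b-b$. Put $L'_s=\Delta_s(b_s)$. The functions $\Delta$ for $(\nu',L')$ and $(\nu'',L)$ are the pieces of $\Delta_s$ on $[0,b_s]$ and $[b_s,r_s]$. Expanding the other terms gives
$$Q_{\chi,r}(\nu,L)-Q_{\chi,b}(\nu',L')-Q_{\chi^b,r-b}(\nu'',L)=\frac12\int[\chi(c\vee b)+\chi(c\wedge b)-\chi(c)-\chi(b)]\,\nu(dc).\tag{4}$$
The right side is nonnegative. ∎

**Lemma 6.** *The function $P$ is $C^1$ on $(0,\infty)$. For each $y>0$, either $P(y)=yE_*$, or there is $q\in[0,1)^D$ with the following properties. Put $\chi=\xi^q$, $r=1-q$ and $L=L(q,y)$. Then*
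$$P(y)=y\,\mathrm{GS}(\xi,q)+yQ_{\chi,r}(y\delta_0,L),\tag{5}$$
$$\chi(b)<\sum_s\lambda_s\int_0^{b_s}\frac{(b_s-u)\,du}{(L_s+y(r_s-u))^2}\qquad(0\le b\le r,\ b\ne0).\tag{6}$$
*Moreover, $\partial_s\xi(q)=0$ whenever $q_s=0$.*

*Proof.* A minimizer $(\nu,L)$ exists by compactness, since $Q\to\infty$ when some $L_s$ tends to $0$ or $\infty$. Mass at the corner $1$ has no effect, so we may take $|\nu|=y$. The convex function $y'\mapsto P(y')/y'$ is touched from above at $y$ by the smooth function $Q(y'\nu/y,L)$. It is therefore differentiable everywhere, hence $C^1$.

By (2), $\nabla\Gamma(1)=0$ and $\nu$ is supported on the maximizers of $\Gamma$. By supermodularity there is a greatest maximizer $q$.

We claim that $\nabla\Gamma(q)=0$. If $q_s=0$, then $\partial_s\Gamma(q)=\partial_s\xi(q)\ge0$. If $q_s=1$, then $\partial_s\Gamma(q)=\partial_s\xi(q)-\partial_s\xi(1)\le0$. In both cases maximality forces equality. The second case and irreducibility also show that either $q=1$ or $q<1$ in every coordinate.

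By (2) and convexity, $(\nu,\Delta(q))$ minimizes $Q_{\xi,q}$ without a mass constraint. If $q=1$, this gives $P(y)=yE_*$.

Otherwise $\Delta_s(u)=L_s+y(1-u)$ on $[q_s,1]$, and $\nabla\Gamma(1)=\nabla\Gamma(q)$ reads $L=L(q,y)$. The right side of (4) vanishes for $b=q$, which gives (5). Inequality (6) is $\Gamma(q+b)<\Gamma(q)$. ∎

**Lemma 7.** *If $G$ has mixture $\chi$, then for all $y>0$ and $L>0$,*
$$\limsup N^{-1}\log\mathbb E\exp(y\max_{S(r)}G)\le yQ_{\chi,r}(y\delta_0,L).$$

*Proof.* Take $r=1$, write $Q=Q_{\chi,1}(y\delta_0,L)$, and fix $h>0$. Add a species of dimension $\alpha N$. Let $\tilde G$ have covariance $N\langle\tau,\tau'\rangle^k\chi(\langle x,x'\rangle)$, where $\eta=e^{-2h/\alpha}/4$ and $k=\lceil1/(\alpha\eta)\rceil$. Lemma 4, with the new coordinate of $L$ equal to $\alpha/k$, gives
$$\limsup N^{-1}\mathbb E\max\tilde G\le Q+\frac{\alpha\chi(1)}2+\frac\alpha{2y}\log\Big(1+\frac{yk}\alpha\Big)=Q+\frac hy+o_\alpha(1).$$

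By a volume bound, the new sphere contains $n=\lceil e^{hN}\rceil$ points with $|\langle\tau_i,\tau_j\rangle|\le1-\eta$ for $i\ne j$. Thus $|\langle\tau_i,\tau_j\rangle|^k\le e^{-1/\alpha}$. Add to each field $\tilde G(\tau_i,\cdot)$ an independent Gaussian of variance $Ne^{-1/\alpha}\chi(1)$. The increments of the resulting process dominate those of $n$ independent copies $G_i$ of $G$. The Sudakov–Fernique inequality and $\alpha\to0$ give
$$\limsup N^{-1}\mathbb E\max_i\max_SG_i\le Q+h/y.$$
By concentration and independence, $\mathbb P(\max G>N(Q+h/y+\delta))\le e^{-hN}$ for each $\delta>0$ and large $N$. Sum over a grid of values of $h$, using Gaussian concentration for the far tail. ∎

## 3. A smooth count

In Sections 3–6 we fix $y>y_0$.

### 3.1 Hessians

Suppose $G$ has mixture $\chi$, with $r>0$ and $\nabla^2\chi(r)=\Xi$. At $v\in S(r)$, define the *radial vector* $R(v)=\langle v,\nabla G(v)\rangle/r$. The Riemannian Hessian is $\mathsf W-R(v)$, where $\mathsf W$ is the tangential part of $\nabla^2G(v)$.

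Differentiating the covariance shows that $\mathsf W$ is independent of $(G(v),\nabla G(v))$. It is a symmetric Gaussian matrix with independent entries, of variance $(1+\delta_{ij})N\Xi_{st}/(N_sN_t)$ in block $(s,t)$.

We use the following standard facts [AEKN]. The spectral measure of $R-\mathsf W$ converges to a compactly supported law $\mu_R$, and whp there are no outliers. For $\operatorname{Im}z>0$, the normalized block traces of $(R-\mathsf W-z)^{-1}$ converge to the unique $K$ with $\operatorname{Im}K>0$ such that $\mathsf R(K)=R-z$, where
$$\mathsf R(K)=1/K+(\Xi K)/\lambda.$$

Spectral measures concentrate at speed $N^2$ [GZ], so a net argument makes their convergence uniform in $v$ and in bounded $R$. Let $\Omega$ be the event that $\|G\|\le C_0$ and this uniform approximation holds with error $o(1)$. For any $B$, we have $\mathbb P(\Omega^c)\le e^{-BN}$ if $C_0$ and $N$ are large.

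Let $\mathcal O=\{R:\operatorname{supp}\mu_R\subset(0,\infty)\}$, an open increasing set. On it, put $\mathcal D(R)=\int\log t\,\mu_R(dt)$. Write $M(K)=\operatorname{diag}(\lambda/K^2)-\Xi$. The next lemma is essentially known; compare [HS2].

**Lemma 8.** *One has $\mathcal O=\{\mathsf R(K):K>0\text{ strictly stable}\}$, and $\mathcal D(\mathsf R(K))=\frac12K\cdot\Xi K-\lambda\cdot\log K$.*

*Proof.* For $R\in\mathcal O$, the vector $K=\nabla\mathcal D(R)/\lambda$ solves $\mathsf R(K)=R$. Differentiating gives $M(K)\,dK=-\lambda\,dR$. Since $\mathcal D$ is concave, $M(K)\succ0$.

Conversely, suppose $M(K)\succ0$. Its inverse has nonnegative entries. So the local analytic solution $K+zM(K)^{-1}\lambda+O(z^2)$ has positive imaginary part when $z$ does, and is real for real $z$. Hence $0\notin\operatorname{supp}\mu_{\mathsf R(K)}$. The same holds for $tK$ with $0<t\le1$. The support is positive for small $t$, and so by continuity for $t=1$.

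Finally, the two sides of the formula have the same gradient in $K$, and their difference vanishes as $K\to0$. ∎

We need a convex dual of $\mathcal D$. For $K,L>0$, set
$$h_K(L)=\lambda\cdot\mathsf R(K)L-1-\tfrac12K\cdot\Xi K+\lambda\cdot\log K,\qquad\Theta(L)=\min_{0<K\le L}h_K(L).$$
Substituting $K=\theta L$ gives $\Theta(L)=\Psi(L)+\lambda\cdot\log L$, where
$$\Psi(L)=\min_{\theta\in(0,1]^D}\Big\{\lambda\cdot\big(\tfrac1\theta-1+\log\theta\big)+\tfrac12L\cdot\Xi L-\tfrac12(L-\theta L)\cdot\Xi(L-\theta L)\Big\}.$$
The function $\Psi$ is continuous on $[0,\infty)^D$.

**Lemma 9.** *One has $\Theta=\min_{K\text{ stable}}h_K$. Hence $\Theta$ is concave. For stable $L$, $\Psi(L)=\frac12L\cdot\Xi L$. For $R=\mathsf R(K)\in\mathcal O$ with $K$ strictly stable,*
$$\mathcal D(R)=\min_{L>0}\{\lambda\cdot RL-1-\Theta(L)\},\tag{7}$$
*and the minimum is attained at $L=K$.*

*Proof.* For stable $K,K'$,
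$$h_{K'}(K)-h_K(K)=\lambda\cdot\Big(\frac K{K'}-1-\log\frac K{K'}\Big)-\frac12(K-K')\cdot\Xi(K-K')\ge0.\tag{8}$$
Indeed, the first term is at least $\frac12\lambda\cdot(K-K')^2/(K\vee K')^2$. For the second, split $K-K'$ into its positive and negative parts. The cross term has the favorable sign. Apply stability of $K$ to the positive part and of $K'$ to the negative part.

Now let $K$ attain $\Theta(L)$, and put $d=L-K\ge0$. The gradient of $h_K(L)$ in $K$ is $-M(K)d$. So $(M(K)d)_s\ge0$, with equality if $d_s>0$. If $d_s=0$, this coordinate equals $-(\Xi d)_s\le0$. Thus $M(K)d=0$.

If $d\ne0$, Perron–Frobenius shows that $K$ is stable. If $d=0$, second-order optimality gives $e\cdot M(K)e\ge0$ for all $e\ge0$, which again implies stability. For any stable $K'$,
$$\lambda\cdot\mathsf R(K')d=\lambda\cdot d\,(1/K'+K'/K^2)\ge2\lambda\cdot d/K=\lambda\cdot\mathsf R(K)d.$$
Together with (8), this gives $h_{K'}(L)\ge h_K(L)$, which is the first claim. The others follow from (8) and Lemma 8. ∎

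### 3.2 Definition and mean

Fix $\varepsilon\in(0,\infty)^D$ and $a\in[0,1]^D$, and put $r=1-a$. Let $G$ have mixture $\chi$, equal to $\xi^a$ plus a possibly zero linear mixture. Define
$$c_r(\ell)=\lambda\cdot\big(\varepsilon y\sqrt r\,\ell-\log\ell-\tfrac12\log(e\varepsilon)\big)-\Psi(\sqrt r\,\ell)$$
for $\ell>0$, and $c_r=+\infty$ otherwise. By Lemma 9 it is convex when $r>0$, and by continuity for all $r$.

For $x\in S$, write $v=\sqrt r\,x$. For a subspace $U$, define
$$\omega_U(x)=yG(v)+\inf_{w\perp U}\Big\{w\cdot\nabla G(v)+\tfrac12w\cdot\varepsilon w+Nc_r(\langle w,x\rangle)\Big\}.$$
Write $\omega=\omega_{\{0\}}$, and let $w(x)$ be its minimizer. The *smooth count* is
$$Z=\int_Se^{\omega}\,d\sigma.$$

Let $g$ be the projection of $\nabla G(v)$ on the tangent space of $S$ at $x$, and let $\rho_s=x^s\cdot\nabla G(v)/N$. Then $w(x)=\ell x-\varepsilon^{-1}g$ and
$$\omega(x)=yG(v)-\tfrac12g\cdot\varepsilon^{-1}g+N\varphi_r(\rho),\qquad\varphi_r(\rho)=\min_\ell\{\ell\cdot\rho+\tfrac12\lambda\cdot\varepsilon\ell^2+c_r(\ell)\}.\tag{9}$$
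By strong convexity, the minimizer $\ell=\nabla\varphi_r(\rho)$ is Lipschitz in $\rho$. For bounded $\rho$ it stays in a compact subset of $(0,\infty)^D$, uniformly in $r$. Thus
$$|w|\le C\sqrt N(1+\|G\|),\qquad -CN(1+\|G\|)^2\le\omega\le CN(1+\|G\|).$$

Take two points $x_1,x_2$ and put $c=\langle v_1,v_2\rangle$. The envelope theorem gives
$$\frac{\nabla_J\omega(x_1)\cdot\nabla_J\omega(x_2)}N=y^2\chi(c)+\nabla\chi(c)\cdot\big(y\langle w_1,v_2\rangle+y\langle v_1,w_2\rangle+\langle w_1,w_2\rangle\big)+\langle w_1,v_2\rangle\cdot\nabla^2\chi(c)\langle v_1,w_2\rangle.$$
In particular, $\log Z$ is $C\sqrt N$-Lipschitz on each convex set $\{\|G\|\le C_0\}$. So $N^{-1}\log Z$ concentrates around its mean.

Call a probability measure $\mu$ *$\delta$-spread* if $\int(e\cdot v)^2d\mu\le\delta^2N$ for every unit vector $e$. For such a measure, on $\{\|G\|\le C_0\}$, the last display gives
$$\Big|\int\nabla_J\omega\,d\mu\Big|^2\le CN(\delta+|\nabla\chi(0)|).\tag{10}$$

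For $\chi=\xi^a$, define
$$F_\varepsilon(a)=\limsup N^{-1}\mathbb E\log Z,$$
where the limsup is over all sequences of dimensions with $N_s/N\to\lambda_s$. Build these Hamiltonians from common pure components. Then (9) shows that the functions under the limsup are equicontinuous on $[0,1]^D$. Hence $F_\varepsilon$ is continuous and bounds them up to a uniform $o(1)$.

We now compute the mean, still for $\chi=\xi^a$. Put $\beta=\varepsilon+\nabla\chi(r)/\lambda$ and
$$\mathcal V(\ell)=\frac{\operatorname{Var}(yG(v)+N\ell\cdot\rho)}{2N}=\tfrac12\big[y^2\chi(r)+\nabla\chi(r)\cdot(2y\sqrt r\ell+\ell^2)+\sqrt r\ell\cdot\Xi\sqrt r\ell\big].$$
The vector $g$ is independent of $(G(v),\rho)$, and its coordinates in block $s$ have variance $\beta_s-\varepsilon_s$. So for each $\ell$,
$$\limsup N^{-1}\log\mathbb EZ\le\mathcal A(\ell):=\mathcal V(\ell)+\tfrac12\lambda\cdot\varepsilon\ell^2+c_r(\ell)-\tfrac12\lambda\cdot\log(\beta/\varepsilon).$$

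Let $\ell^a>0$ solve $\beta\ell(\ell+y\sqrt r)=1$, and set $L^a=\sqrt r\,\ell^a$. For $a<1$ we have $L^a\le L(a,y)$. Thus $L^a$ is stable, also on the boundary by continuity. Comparison with $\varepsilon/2$ shows that it is strictly stable.

Hence $\Psi$ is quadratic near $L^a$, and differentiation shows that $\ell^a$ minimizes the strongly convex function $\mathcal A$. Substituting,
$$F_\varepsilon(a)\le A_\varepsilon(a):=\mathcal A(\ell^a)=y\big[Q_{\chi,r}(y\delta_0,L^a)+\tfrac12\lambda\cdot\varepsilon L^a\big].\tag{11}$$
For $a<1$, the last expression also defines $A_0(a)$.

### 3.3 Comparison with true maxima

**Lemma 10.** *Let $\tau>0$ be small, and put $\varepsilon=\tau\nabla\xi(1)/((1-\tau)\lambda)$. Let $Z$ be the smooth count of $H$, with $a=0$. If $Z\le e^{Nf}$ whp, then $\mathcal Z_N(y)\le e^{N(f+C\tau)}$ whp. Also, for large $N$,*
$$\mathbb E[\mathcal Z_N(y);\Omega]\le e^{C\tau N}\,\mathbb EZ.$$
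*The constant $C$ does not depend on $\tau$.*

*Proof.* On $\Omega$, for large $N$, every local maximum $x$ has $\operatorname{supp}\mu_{R(x)}\subset[-\tau,\infty)$. This follows from the uniform spectral approximation and compactness in $R$. Consequently
$$R(x)+2\tau\in\mathcal O,\qquad \log|\det\operatorname{Hess}H(x)|\le N\big(\mathcal D(R(x)+2\tau)+\tau\big).\tag{12}$$

Let $H'$ be an independent copy of $H$, and put $H_0=\sqrt{1-\tau}H+\sqrt\tau H'$. Then $H=\sqrt{1-\tau}H_0+\sqrt\tau H_1$, with $H_0,H_1$ independent copies.

Call a maximum *regular* if $\Omega$ holds and the normalized values and radial vectors of $H$ and $H_0$ there differ by at most $C\tau$. Given $H\in\Omega$, each maximum is regular with probability $1-o(1)$. So whp the regular maxima carry at least half of $\mathcal Z_N(y)$.

Use (7), (12) and $C\tau\ell\le\varepsilon\ell^2/2+C'\tau$. At a regular maximum they give
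$$\log|\det\operatorname{Hess}H|\le N\big[\varphi_1(\rho)+\tfrac12\lambda\cdot\log\varepsilon-\tfrac12+C\tau\big],$$
where $\rho$, and $g$ below, are computed from $H_0$.

Given $H_0$, the density at zero of the spherical gradient of $H$ is
$$\prod_s(2\pi(1-\tau)\varepsilon_s)^{-(N_s-1)/2}\,e^{-g\cdot\varepsilon^{-1}g/2}.$$
Also $\operatorname{vol}S=(2\pi e)^{N/2}e^{o(N)}$. By the Kac–Rice formula and (9), the conditional mean weight of the regular maxima is at most $e^{C\tau N}Z(H_0)$. Both claims follow, the first by Markov's inequality. ∎

A *$\kappa$-well* is a critical point whose Riemannian Hessian is $\preceq-\kappa$. If $U$ is split, each *slice* $S(r)\cap\{P_Uv=u\}$ is a product of spheres. Its radial vector is computed using $P_{U^\perp}v$.

In the next two lemmas all coordinates of $\varepsilon$ are equal and $r>0$.

**Lemma 11.** *Assume $\Omega$. Let $U$ be split and of bounded dimension. Let $v=\sqrt r\,x$ be a $\kappa$-well on a slice whose radii are at least $c\sqrt N$, with radial vector in a fixed compact subset of $\mathcal O$. Then $\omega_U\le C(\varepsilon)N$ on the ball $\mathcal B=\{|x'-x|\le\varepsilon^{1/4}\sqrt N\}$, and*
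$$\log\int_{\mathcal B}e^{\omega_U}d\sigma\ge yG(v)-o_\varepsilon(1)N.$$
*If $U=\{0\}$, the matching upper bound also holds.*

*Proof.* Let $g$ denote the gradient along slices, and $R$ the radial vector of the well. Minimize over $w$ and use (7). On $\mathcal B$ this gives the bound on $\omega_U$, and
$$e^{\omega_U}d\sigma=e^{yG(v)+N\mathcal D(R)+o_\varepsilon(1)N}(2\pi\varepsilon)^{-N/2}e^{-|g|^2/2\varepsilon}\,d\mathrm{vol}_{S(r)}.$$
On the slice, in normal coordinates $d$ centered at $v$,
$$|g|=(1+O(\varepsilon^{1/4}))\,|\operatorname{Hess}\cdot d|.$$
So the Gaussian factor integrates to $|\det\operatorname{Hess}|^{-1}e^{o_\varepsilon(1)N}$. On $\Omega$, the determinant is $e^{N\mathcal D(R)+o(N)}$. If $U\ne\{0\}$, integrate also over the slices within distance 1, at a cost of $e^{o(N)}$. ∎

**Lemma 12.** *Let $a<1$, $\chi=\xi^a$ and $L=L(a,y)$. Put $E^\circ=y\chi(r)+L\cdot\nabla\chi(r)$ and $4\kappa=\min\operatorname{supp}\mu_{\mathsf R(L)}>0$. Call $x$ good if $\Omega$ holds and $\sqrt r\,x$ is within $C\sqrt{\varepsilon N}$ of a $2\kappa$-well $v$ satisfying*
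$$|G(v)/N-E^\circ|+|R(v)-\mathsf R(L)|\le o_\varepsilon(1).$$
*Let $Z_{\rm good}$ be the contribution of good points to $Z$. For small $\varepsilon$,*
$$\mathbb EZ_{\rm good}\sim\mathbb EZ=e^{NA_\varepsilon(a)+o(N)}.$$

*Proof.* Fix $x$ and tilt the law of $G$ by $e^{\omega(x)}$. By (9), $g$ becomes a centered Gaussian with variances at most $\varepsilon$.

The concave function $\varphi_r$ has gradient $\ell^a$ at $\nabla\mathcal V(\ell^a)$, since $\ell^a$ minimizes $\mathcal A$. Laplace's method for the Gaussian vector $(G(v)/N,\rho)$ therefore gives the formula for $\mathbb EZ$. It also shows that, under the tilt,
$$\rho\to\nabla\mathcal V(\ell^a),\qquad G(v)/N\to y\chi(r)+L^a\cdot\nabla\chi(r).$$
As $\varepsilon\to0$, the radial vector $\rho/(\lambda\sqrt r)$ tends to $\mathsf R(L)$.

The law of $\mathsf W$ is unchanged, so whp the Hessian is $\preceq-3\kappa$. Given its value and gradient at $v$, the field $G$ is a polynomial of bounded norm plus a centered Gaussian field of smaller covariance. So $\Omega$ holds whp, with $C_0$ independent of $\varepsilon$. A small gradient and a uniformly negative Hessian then produce the nearby well. ∎

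Suppose $\xi$ has no linear term. Lemmas 10–12 give the annealed formula
$$\lim N^{-1}\log\mathbb E\mathcal Z_N(y)=A(y):=yQ_{\xi,1}(y\delta_0,L(0,y))\qquad(y>y_0).\tag{13}$$
The event $\Omega^c$ is negligible here for large $C_0$. Indeed, $H$ is almost surely Morse, so by Bézout's theorem it has at most $C^N$ critical points.

## 4. Localization

**Lemma 13.** *In the setting of Section 3.2, fix $k,B,\delta>0$. For large $N$, the following holds with probability at least $1-e^{-BN}$. For every subspace $U$ with $\dim U\le k$ and every nonempty Borel set $T\subset S$, there is $z$ in the closed convex hull of $\sqrt r\,T$ such that*
$$\log\int_Te^{\omega_U\wedge BN}d\sigma\le yG(z)+NF_\varepsilon(a+\langle z,z\rangle)+\delta N.$$

*Proof.* Work on $\{\|G\|\le C_0\}$ and call the integral $I$. We may assume $I\ge e^{-CN}$, since otherwise the claim is trivial. The normalized integrand then defines a probability measure $\mu$ with density at most $e^{CN}$. We prove the claim with $5\delta$ in place of $\delta$.

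*Step 1: a tilt with bounded covariance.* Choose $h$ maximizing $\log\int e^{h\cdot x}d\mu-|h|^2/(2\delta)$. Let $\mu_h\propto e^{h\cdot x}\mu$, and let $m$ be its mean. The optimality conditions give
$$h=\delta m,\qquad\operatorname{Cov}(\mu_h)\preceq\delta^{-1}.$$
In particular, $\mu_h\le e^{2\delta N}\mu$.

Put $z=\sqrt r\,m$, $b=\langle z,z\rangle$ and $t=1-\langle m,m\rangle$. Choose a split subspace $V$, of dimension $k+2$ in each species, containing $U$, $m$ and $\nabla G(z)$. By the covariance bound, the set
$$T'=\{x\in S:|P_Vx-m|\le C\}$$
has $\mu_h$-mass at least $1/2$, for a suitable $C=C(k,\delta)$. Hence $\sigma(T')\ge e^{-CN}$. This forces $t\ge c>0$, and then
$$\sigma(T')\le\exp\big(\tfrac N2\lambda\cdot\log t+o(N)\big).\tag{14}$$

*Step 2: projection to the band.* For $x\in T'$, let $x'\in S\cap V^\perp$ be the blockwise normalization of $P_{V^\perp}x$. Then $|x-m-\sqrt t\,x'|=O(1)$.

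Let $G'$ be the band Hamiltonian (1), which has mixture $\xi^{a+b}$. Let $\omega'$ be its weight at radius $r-b=rt$. The minimizer $w'\in V^\perp$ for $\omega'(x')$ is a competitor for $\omega_U(x)$. Since $\nabla G(z)\in V$ and
$$c_r(\sqrt t\,\ell)=c_{rt}(\ell)-\tfrac12\lambda\cdot\log t,$$
we get
$$\omega_U(x)\le yG(z)+\omega'(x')-\tfrac N2\lambda\cdot\log t+o(N).\tag{15}$$

Let $\mu'$ be the law of $x'$ under $\mu_h(\cdot\mid T')$. Under $\sigma(\cdot\mid T')$, the law of $x'$ is the uniform measure $\sigma'$. So (14) and (15) give
$$d\mu'/d\sigma'\le I^{-1}e^{yG(z)+\omega'+3\delta N}.$$
The second moment matrix of $\mu'$ is bounded by a constant. Taking logarithms and integrating against $\mu'$ yields
$$\log I\le yG(z)+Y(V,z)+3\delta N,$$
where
$$Y(V,z)=\sup\Big\{\int\omega'\,d\pi-\mathrm{KL}(\pi\,\|\,\sigma'):\int x'x'^{\top}d\pi\preceq\sqrt N\Big\}.$$

*Step 3: a uniform bound on $Y$.* Fix a deterministic pair $(V,z)$. Every admissible $\pi$ is $N^{-1/4}$-spread, and $G'$ has no linear term. By (10), $Y$ is $CN^{3/8}$-Lipschitz in the coefficients of $G'$ on the convex set $\{\|G'\|\le C\}$.

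Also $Y\le\log\int e^{\omega'}d\sigma'$, which whp is at most $N(F_\varepsilon(a+b)+\delta/2)$. Gaussian concentration for a Lipschitz extension of $Y$ therefore gives
$$\mathbb P\big(Y>N(F_\varepsilon(a+b)+\delta),\ \|G\|\le C_0\big)\le e^{-cN^{5/4}}.$$
The pairs $(V,z)$ have a $1/N$-net of size $e^{CN\log N}$. On $\{\|G\|\le C_0\}$, passing to the nearest net point changes $Y$ by $o(N)$. A union bound finishes the proof. ∎

## 5. The upper bound

**Proposition 14.** *For all $\varepsilon>0$ and $a\in[0,1]^D$, $F_\varepsilon(a)\le P_\varepsilon(\xi^a,1-a)$.*

*Proof.* Suppose the continuous function $f(a)=F_\varepsilon(a)-P_\varepsilon(\xi^a,1-a)$ has maximum $f_*>0$. Among its maximizers, choose $a$ with $\sum_sa_s$ largest. Put $\chi=\xi^a$ and $r=1-a$, and take a sequence of dimensions that attains $F_\varepsilon(a)$.

Add to $G(v)$ the field $\sqrt t\,h\cdot v$, where $h$ is an independent standard Gaussian vector. The mixture becomes $\chi_t(b)=\chi(b)+t\lambda\cdot b$. Let $Z_t$ be the smooth count and $\mu_t=e^\omega\sigma/Z_t$ its Gibbs measure. We compare two estimates of the growth of $\mathbb E\log Z_t$.

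*Step 1: the growth allowed by the formula.* Let $(\nu,L)$ attain $P_\varepsilon(\chi,r)$, with $L_s=0$ when $r_s=0$. Using this pair as a competitor,
$$P_\varepsilon(\chi_t,r)\le P_\varepsilon(\chi,r)+\tfrac{ty}2\,\lambda\cdot\Delta(0).$$
By Lemmas 4, 5 and 13, whp, for all $U$ and $T$ as in Lemma 13,
$$\frac1N\log\int_Te^{\omega_U\wedge BN}d\sigma\le F_\varepsilon(a)+\frac{ty}2\lambda\cdot\Delta(0)-\big(f_*-f(a+\langle z,z\rangle)\big)+o(1).\tag{16}$$

We claim that
$$\lambda\cdot\Delta(0)<\lambda\cdot(L^a+yr).\tag{17}$$
If $r_s>0$, stationarity in $L_s$ and concavity of $\Delta_s$ give
$$\frac{r_s}{L^a_s(L^a_s+yr_s)}=\beta_s=\int_0^{r_s}\frac{du}{\Delta_s(u)^2}\le\frac{r_s}{L_s\Delta_s(0)}.$$
Also $L_s\ge\Delta_s(0)-yr_s$. Hence $\Delta_s(0)\le L_s^a+yr_s$. Equality requires $L_s=L^a_s$, $|\nu|=y$, and $b_s=0$ for $\nu$-almost every $b$.

Equality in every coordinate would thus give $P_\varepsilon(\chi,r)=A_\varepsilon(a)\ge F_\varepsilon(a)$, by (11). This contradicts $f_*>0$, and (17) follows.

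*Step 2: the Gibbs measure has zero overlap.* As a function of the added field, $\omega$ has gradient $yv+w$. By (9), its Laplacian is $-\sum_sN_s/\varepsilon_s+O(1)$. The heat equation gives
$$\frac d{dt}\mathbb E\log Z_t=\frac12\,\mathbb E\Big[\mu_t(|yv+w|^2)-|\mu_t(yv+w)|^2\Big]-\sum_s\frac{N_s}{2\varepsilon_s}+O(1).\tag{18}$$
In particular, $N^{-1}\log Z_t\ge F_\varepsilon(a)-Ct-o(1)$ whp.

Fix $\delta>0$. We show that for small $t$, whp,
$$\mu_t\text{ is }\delta\text{-spread},\qquad|\mu_t(w)|\le\delta\sqrt N.\tag{19}$$

If the first property fails, some half-space $T=\{e\cdot v\ge\delta\sqrt N/2\}$ has mass at least $\delta^2/4$. The point $z$ in (16) then satisfies $|z|\ge\delta\sqrt N/2$. By the choice of $a$, we have $f_*-f(a+\langle z,z\rangle)\ge c(\delta)>0$. For small $t$, this contradicts the lower bound on $Z_t$.

If the second property fails, let $U$ be the line spanned by $\mu_t(w)$. On a set of mass at least $c\delta$, we have $|P_Uw|\ge\delta\sqrt N/2$. There, strong convexity in $w$ gives $\omega_U\ge\omega+c\delta^2N$. For large $B$ and small $t$, this contradicts (16) with $T=S$.

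*Step 3: the actual growth.* By (10) and (19), whp $|\mu_t(\nabla_J\omega)|\le o_t(1)\sqrt N$. For a linear statistic $X(x)=e(x)\cdot J$, Gaussian integration by parts gives
$$\mathbb E\mu_t(X\psi)=\mathbb E\mu_t\big(\partial_e\psi+\psi\,\partial_e\omega-\psi\,e\cdot\mu_t(\nabla_J\omega)\big).\tag{20}$$

First let $X=\psi$ run over the coordinates of $g^s$, and sum. Their variance is $\beta_s-\varepsilon_s+t$. The last terms in (20) sum to $o_t(1)N$, by Cauchy–Schwarz. Thus
$$\mathbb E\mu_t(|g^s|^2)=(\beta_s-\varepsilon_s)\big(N_s-\mathbb E\mu_t(|g^s|^2)/\varepsilon_s\big)+o_t(1)N.$$
Equivalently,
$$\frac{\mathbb E\mu_t(|g^s|^2)}{N_s\varepsilon_s^2}-\frac1{\varepsilon_s}=-\frac1{\beta_s}+o_t(1).$$

Next take $X=\rho_s$ and $\psi=\rho_s-\partial_s\mathcal V(\ell)$, which is Lipschitz in $\rho$. Here $|e|^2=O(1/N)$, $\partial_e\psi=O(1/N)$, and $\partial_e\omega=\partial_s\mathcal V(\ell)+O(t(1+|\ell|))$. So (20) gives
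$$\mathbb E\mu_t(|\rho-\nabla\mathcal V(\ell)|^2)=o_t(1).$$
By (9), $\nabla\mathcal V(\ell)-\rho$ is a subgradient of $\mathcal A$ at $\ell$. Strong convexity yields $\mathbb E\mu_t(|\ell-\ell^a|^2)=o_t(1)$.

Finally, $yv+w=(y\sqrt r+\ell)x-\varepsilon^{-1}g$ is an orthogonal sum. Substituting in (18) and using (19),
$$\frac1N\frac d{dt}\mathbb E\log Z_t=\frac12\lambda\cdot\Big((y\sqrt r+\ell^a)^2-\frac1\beta\Big)+o_t(1)=\frac y2\,\lambda\cdot(L^a+yr)+o_t(1).$$
Integrate from $0$ to a small $t$. By (17), the result contradicts (16) with $T=S$ and $U=\{0\}$. ∎

Now apply Lemma 13 to $H$ with $a=0$, followed by Lemma 4, Proposition 14 and Lemma 5. For fixed $\varepsilon,k,B$, whp,
$$\sup_{\dim U\le k}\frac1N\log\int_Se^{\omega_U\wedge BN}d\sigma\le P_\varepsilon(\xi,1)+o(1).\tag{21}$$
For $U=\{0\}$ and large $B$, the truncation is whp inactive. Since $P_\varepsilon(\xi,1)\to P(y)$ as $\varepsilon\to0$, Lemma 10 gives
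$$N^{-1}\log\mathcal Z_N(y)\le P(y)+o(1)\quad\text{whp.}$$

## 6. The lower bound

If $P(y)=yE_*$, the global maximum gives the lower bound. Otherwise take $q,r,\chi,L$ from Lemma 6, and $\kappa,E^\circ$ from Lemma 12 with $a=q$.

In this section the constants $C,c,\varrho$ depend only on $\xi,\lambda,y$. We choose small parameters in the order
$$\delta_1,\ \theta,\ \tau,\ \eta,\ \delta_2,\ \varepsilon,$$
each sufficiently small in terms of the preceding ones.

### Step 1. Many spread wells in the band model

**Claim.** *With probability at least $e^{-N}$, a Hamiltonian $G$ with mixture $\chi$ satisfies $\|G\|\le C$ and has distinct $2\kappa$-wells $v_\alpha\in S(r)$, with probability weights $\mu_\alpha$, such that*
$$|G(v_\alpha)/N-E^\circ|+|R(v_\alpha)-\mathsf R(L)|\le\eta,\qquad\mu_\alpha\le e^{N(yE^\circ-A_0(q)+\eta)},\tag{22}$$
$$\mu\{\alpha:e\cdot v_\alpha\ge2\delta\sqrt N\}\le e^{-c(\delta)N/2}\qquad(|e|=1,\ \delta\in\{\delta_1,\delta_2\}).\tag{23}$$
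*Here $c(\delta)>0$ does not depend on the other small parameters.*

To prove this, define
$$Y_\delta=\sup\big\{e^{yG(z)+NP_\varepsilon(\chi^b,r-b)}:b=\langle z,z\rangle\le r,\ |z|\ge\delta\sqrt N\big\}.$$
Fix $b$ and $y'\ge y$. By Jensen's inequality and Lemma 7 at $y'$, the mean of the supremum over $S(b)$ has exponent at most
$$yQ_{\chi,b}\big(y'\delta_0,L^q+y(r-b)\big)+yQ_{\chi^b,r-b}(y\delta_0,L^q)+\tfrac y2\lambda\cdot\varepsilon L^q.$$
At $y'=y$, this equals $A_\varepsilon(q)$, by (4). Its derivative in $y'$ there is negative, by (2), (6) and $L^q\le L$. The derivative is bounded away from zero for $\lambda\cdot b\ge\delta^2/2$, uniformly in small $\varepsilon$, and the second derivative is bounded. Taking $y'$ slightly larger than $y$ and discretizing $b$ gives
$$\mathbb EY_\delta\le e^{N(A_\varepsilon(q)-2c(\delta))}.\tag{24}$$

Now use Lemma 13 and Proposition 14. Outside an event of probability $e^{-BN}$, with $B$ arbitrarily large,
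$$\sup_{|e|=1}\int_{e\cdot v\ge\delta\sqrt N}e^\omega d\sigma\le e^{o(N)}Y_\delta,\qquad Z\le e^{o(N)}\max\big\{Y_\delta,\ e^{N(A_\varepsilon(q)+o_\delta(1))}\big\}.$$
The second bound and (24) imply $\mathbb E[Z;Z>e^{\zeta N}\mathbb EZ]=o(\mathbb EZ)$ for every $\zeta>0$. By Lemma 12, it follows that
$$\mathbb P(Z_{\rm good}\ge\mathbb EZ/2)\ge e^{-o(N)}.$$
By Markov's inequality, we may also require $Y_\delta\le e^{N(A_\varepsilon(q)-c(\delta))}$ for $\delta=\delta_1,\delta_2$.

On this event, map each good point to its nearby well, and let $\mu$ be the image of $e^\omega1_{\rm good}\,\sigma/Z_{\rm good}$. Lemma 11 gives (22), and the half-space bound gives (23). This proves the claim.

### Step 2. Transfer to a band around a ground state

Take an $\eta\sqrt N$-net of $S(q)$ of size at most $(C/\eta)^N$. For each net point $m$, choose a split subspace $V_m\ni m$ with one dimension in each species. Let $G_m$ be the band Hamiltonian (1) of $H$ on $V_m^\perp$.

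By Gaussian isoperimetry and a union bound, whp the following holds for every $m$. The coefficient vector of $G_m$ is within $C(\eta)\sqrt N$ of that of some $G$ satisfying the claim.

Choose $m$ nearest to a maximizer of $H$ on $S(q)$. Then whp
$$H(m)\ge N(\mathrm{GS}(\xi,q)-C\eta),\qquad|P_{V_m^\perp}\nabla H(m)|\le C\eta\sqrt N.$$
For a species with $q_s=0$, the second bound holds because $\partial_s\xi(q)=0$, so that block of the gradient vanishes.

Write
$$(G_m-G)(v)=N\sum_{j\ge2}T_j[(v/\sqrt N)^{\otimes j}].$$
The symmetric tensors $T_j$ have Frobenius norms at most $C(\eta)$. Let $U$ be the smallest split subspace containing $V_m$ and all eigenvectors of $2T_2$ with eigenvalue above $\kappa/2$. Then $\dim U\le k(\eta)$.

By (23), $\mu$ is $3\delta_2$-spread. Hence
$$\sum_\alpha\mu_\alpha\Big(\sum_j\big|T_j(v_\alpha/\sqrt N,\cdot)\big|_F^2+\frac{|P_Uv_\alpha|^2}N\Big)\le C(\eta)\delta_2^2.$$
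Discard a set of indices of mass at most $1/4$. For the others, $|P_Uv_\alpha|\le\eta\sqrt N$. Moreover, at $v_\alpha$ the function $G_m-G$ has absolute value at most $\eta N$, gradient at most $\eta\sqrt N$, and Hessian within $\eta$ of $2T_2$.

Put $x_\alpha=m+v_\alpha\in S$. By (5) and (22),
$$\mu_\alpha\le e^{yH(x_\alpha)-NP(y)+C\eta N}.\tag{25}$$
On the $U$-slice through $x_\alpha$, the gradient of $H$ at $x_\alpha$ is at most $C\eta\sqrt N$, and its Hessian is $\preceq-\kappa$. The points $x_\alpha$ are $c\sqrt N$-separated, because the $v_\alpha$ are distinct $2\kappa$-wells.

### Step 3. Control of the directions in $U$

Fix a sufficiently small constant $\varrho>0$. Let $u\in U$ satisfy $|u-m|\le2\varrho\sqrt N$. By uniform concavity, $H$ has a $\kappa/2$-well $x_\alpha(u)$ on the slice $\{P_Ux=u\}$, within $C\varrho\sqrt N$ of $x_\alpha$. Its radial vector is close to $\mathsf R(L)$.

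For fixed $u$ these wells are separated. So Lemma 11 and the upper bound (21) give
$$\sum_\alpha e^{yH(x_\alpha(u))}\le e^{N(P(y)+\eta)}.$$
Together with (25),
$$\sum_\alpha\mu_\alpha e^{y(H(x_\alpha(u))-H(x_\alpha))}\le e^{C\eta N}.$$

Let $u$ range over an $\eta\sqrt N$-net, whose size is bounded in $N$. Let $\mathcal N_\alpha$ be the set of the corresponding points $x_\alpha(u)$. By Markov's inequality, after discarding exponentially small mass, $H\le H(x_\alpha)+C\eta N$ on $\mathcal N_\alpha$. Renormalize $\mu$.

Take $x\in S$ with $|x-x_\alpha|\le\varrho\sqrt N$. Move it by at most $C\eta\sqrt N$ to a slice of the net, and use concavity on that slice. This gives
$$H(x)\le H(x_\alpha)+C\eta N-c\operatorname{dist}(x,\mathcal N_\alpha)^2.\tag{26}$$

### Step 4. Creating true local maxima

Inequality (26) still allows flat directions. We remove them using an independent copy $H'$ of $H$, working conditionally on $H$.

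Let $H'_3$ and $\xi_3$ be the parts of $H'$ and $\xi$ of degree at least 3. Define
$$e_\alpha=m-(q/r)v_\alpha,\qquad X_\alpha=H_3'(x_\alpha)-H_3'(e_\alpha).$$
With $b=\langle v_\alpha,v_{\alpha'}\rangle$,
$$N^{-1}\mathbb EX_\alpha X_{\alpha'}=\xi_3(q+b)-2\xi_3(q-qb/r)+\xi_3(q+q^2b/r^2)=O(|b|).\tag{27}$$
In particular, all $X_\alpha$ have the same variance, say $Ns^2$.

Put
$$\Phi_\alpha(z)=\mathbb EX_\alpha H'(z)=N\big[\xi_3(\langle x_\alpha,z\rangle)-\xi_3(\langle e_\alpha,z\rangle)\big].$$
Since $\langle e_\alpha,x_\alpha\rangle=0$, the second term vanishes to third order at $x_\alpha$. By assumption, $\nabla\xi_3(1)>0$. So, if $\varrho$ was chosen small enough,
$$\Phi_\alpha(z)\le\Phi_\alpha(x_\alpha)-c_1|z-x_\alpha|^2\qquad(z\in\mathcal N_\alpha).\tag{28}$$

Let $\zeta=c_1\varrho^2/4$. Call $\alpha$ *favorable* if $|H'-\theta\Phi_\alpha|\le\zeta\theta N$ on $\mathcal N_\alpha\cup\{x_\alpha\}$. We show that whp
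$$\mu(\text{favorable})\ge e^{-C\theta N}.\tag{29}$$

Whp, $\max_\alpha|X_\alpha|\le CN$. For $t\le\theta$, the probability measure proportional to $\mu_\alpha e^{tX_\alpha}$ is then at most $e^{2C\theta N}\mu$. Since $\theta\ll c(\delta_1)$, it is $3\delta_1$-spread by (23). Gaussian integration by parts and (27) give
$$\frac d{dt}\mathbb E\log\sum_\alpha\mu_\alpha e^{tX_\alpha}\ge tN(s^2-C\delta_1).$$
By concentration, whp
$$\sum_\alpha\mu_\alpha e^{\theta X_\alpha}\ge e^{N\theta^2(s^2-C\delta_1)/2-o(N)}.$$

Tilting by $e^{\theta X_\alpha}$ shifts the mean of $H'$ to $\theta\Phi_\alpha$. Since $|\mathcal N_\alpha|$ is bounded,
$$\mathbb E\sum_{\alpha\text{ unfavorable}}\mu_\alpha e^{\theta X_\alpha}\le e^{N\theta^2(s^2-\zeta^2/\xi(1))/2+o(N)}.$$
For small $\delta_1$ this is negligible in comparison. So whp the favorable indices carry at least half of the tilted sum, which gives (29).

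Now put $\tilde H=H+\tau H'$, and let $\alpha$ be favorable. Take $x\in S$ with $|x-x_\alpha|=\varrho\sqrt N$. Let $z\in\mathcal N_\alpha$ be nearest to $x$, at distance $d\sqrt N$. Then $|z-x_\alpha|^2\ge N(\varrho^2-2\varrho d)$. By (26), (28) and $\|H'\|\le C$,
$$\frac{\tilde H(x)-\tilde H(x_\alpha)}N\le C\eta-cd^2+C\tau d-\tau\theta(c_1\varrho^2-2\zeta)\le C\eta+C\tau^2-\tfrac12c_1\varrho^2\tau\theta<0.$$
Thus $\tilde H$ has a local maximum in the open ball around $x_\alpha$, with value at least $\tilde H(x_\alpha)$. These balls are disjoint.

The field $\tilde H/\sqrt{1+\tau^2}$ has the law of $H$. By (25) and (29), its weighted count of maxima is whp at least $e^{N(P(y)-C\theta)}$. Since $\theta$ is arbitrarily small, the first statement of Theorem 1 follows.

### End of the proof of Theorem 1

On $(y_0,\infty)$, $P$ is a limit of convex functions, and it is $C^1$ by Lemma 6. Since $P(y)/y\downarrow E_*$, we have $P'(y)\to E_*$ as $y\to\infty$.

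The inequality $\mathrm{Crt}_N(E)\le e^{-NyE}\mathcal Z_N(y)$ gives the upper bound on the count.

For the lower bound, take $E'\in(E,E_*)$ and $y>y_0$ with $P'(y)=E'$. Compare $\mathcal Z_N(y)$ with $\mathcal Z_N(y\pm t)$ for small $t$. For each $\delta>0$, this shows that whp most of $\mathcal Z_N(y)$ comes from maxima with $|H/N-E'|\le\delta$. Hence $N^{-1}\log\mathrm{Crt}_N(E)\ge\Sigma(E')-o(1)$ whp. Let $E'\downarrow E$, using continuity of the concave function $\Sigma$.

Finally, the infimum defining $\Sigma(E)$ is attained, and $P(y)\ge yE_*$. So $\Sigma(E)>0$. ∎

## 7. Pure models and the threshold

### Proof of Theorem 2

List the $n=\sum p_s$ factors of the monomial as $i=1,\dots,n$. For a factor $i$ of species $s$, put
$$a_i=a_s,\qquad k_i=L_s\sqrt{p_s/\lambda_s},\qquad y_i=y\sqrt{p_s/\lambda_s},\qquad\pi_i=\frac{k_i^2}{1+k_i^2}.$$
Since $\Xi=pp^\top-\operatorname{diag}(p)$, the vector $L$ is stable exactly when $\sum_i\pi_i\le1$. With $b_i=\prod_{j\ne i}a_j$, the equation for $L(a,y)$ becomes
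$$y_i=Y(\pi_i)+\frac{b_i}{k_i(1-b_i)}-\frac{k_ia_i}{1-a_i},\qquad Y(\pi)=\frac{1-2\pi}{\sqrt{\pi(1-\pi)}}.\tag{30}$$
Note that $Y'=-1/(2c)$, where $c(\pi)=(\pi(1-\pi))^{3/2}$.

**Step 1: stability at $a=0$ implies stability for all $a$.** Assume $\sum_iY^{-1}(y_i)\le1$. We first show that every positive probability vector $\pi$ satisfies
$$\sum_ic(\pi_i)\big(y_i-Y(\pi_i)\big)\ge0.\tag{31}$$

Let $\pi_1$ be its largest entry, so that $\pi_j<1/2$ for $j\ge2$. For $t_2,\dots,t_n>0$, put $u_j=Y^{-1}(t_j)<1/2$ and $u=\sum_{j\ge2}u_j$. On the convex domain $\{u<1\}$, define $f(t)=Y(1-u)$. With $\phi(u)=u(1-u)/(1-2u)$, differentiation along any line gives
$$f''=\frac3{4c(u)}\Big[\sum_j\frac{(u_j')^2}{\phi(u_j)}-\frac{(u')^2}{\phi(u)}\Big].$$
If $u\ge1/2$, this is nonnegative. If $u<1/2$, it is nonnegative by Cauchy–Schwarz and $\sum\phi(u_j)\le\phi(u)$. So $f$ is convex.

Our assumption says $y_1\ge f(y_2,\dots,y_n)$. The tangent plane of $f$ at $t_j=Y(\pi_j)$ has slopes $-c(\pi_j)/c(\pi_1)$, and (31) follows.

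Suppose now that some $L(a,y)$ is unstable. By continuity we may take $a>0$. Decrease all $k_i$ until $\sum\pi_i=1$. The right side of (30) strictly increases. Multiplying by $c(\pi_i)$ and summing gives
$$\sum_ic(\pi_i)(y_i-Y(\pi_i))<\sum_i\frac{\pi_i(1-\pi_i)^2}{1/b_i-1}-\sum_j\frac{\pi_j^2(1-\pi_j)}{1/a_j-1}.$$
Since $1/b_i-1\ge\sum_{j\ne i}(1/a_j-1)$, Cauchy–Schwarz gives
$$\frac{(1-\pi_i)^2}{1/b_i-1}\le\sum_{j\ne i}\frac{\pi_j^2}{1/a_j-1}.$$
So the right side of the previous inequality is at most zero, contradicting (31).

Thus $y_0$ is determined at $a=0$, where $\pi_i=L_s/(2L_s+y)$. This is the equation stated in Theorem 2.

**Step 2: the minimizer is $y\delta_0$.** Take $\nu=y\delta_0$ and $L=L(0,y)$. Put $\vartheta_i=y/(L_s+y)$, and let $I_i$ be a random integer with $\mathbb P(I_i=j)=(1-\vartheta_i)\vartheta_i^{j-2}$ for $j\ge2$. Expanding in a power series,
$$\Gamma(a)=\prod_ia_i-\sum_i\mathbb E\big[a_i^{I_i}/I_i\big].$$

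We claim that $\max\Gamma=\max(\Gamma(0),\Gamma(1))$, even when the $n$ variables vary independently. As in Lemma 6, a maximizer is a critical point. If its value is positive, all its coordinates are positive and $\mathbb Ea_i^{I_i}=\prod_ja_j$ for each $i$.

So the maximizer lies on the curve $a(t)$, $t\le0$, defined by $\mathbb Ea_i(t)^{I_i}=e^t$. It lies at a zero $t_0$ of
$$\psi(t)=\sum_i\log a_i(t)-t.$$
Each $\log a_i(t)$ is the inverse of an increasing convex function, so $\psi$ is concave. As $\psi(0)=0$, we get $\psi\ge0$ on $[t_0,0]$. The derivative of $\Gamma(a(t))$ has the sign of $\psi(t)$. Hence $\Gamma(a(t_0))\le\Gamma(1)$, which proves the claim.

The number $\Gamma(1)=1-\sum_i\mathbb E[1/I_i]$ increases strictly with $y$ and tends to 1. At $y_0$ it is negative, by Jensen's inequality and $\mathbb EI_i=1/\pi_i$. Let $y_*>y_0$ be its zero.

By (2) and convexity, $P(y)=A(y)$ on $[y_0,y_*]$, and $P(y_*)=y_*E_*$. Direct differentiation gives
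$$A'(y)=y+p\cdot L,\qquad A(y)-yA'(y)=-\tfrac12y^2\Gamma(1).$$
So $A'(y_*)=E_*>E_0$, and the stated parametrization follows. Theorem 1 and (13) prove Theorem 2 for $E\in(E_0,E_*)$.

**Step 3: energies $E\le E_0$.** By homogeneity, $R(x)=(H(x)/N)\,p/\lambda$. For $L=L(0,y_0)$, we have $\mathsf R(L)=E_0p/\lambda$.

This vector is not in $\mathcal O$. Otherwise it would equal $\mathsf R(K)$ for a strictly stable $K\ne L$. The concave function $\Theta$ would then have a common supergradient at $K$ and $L$, contradicting its strict concavity near $K$.

By (12), on $\Omega$ every local maximum therefore has $H/N\ge E_0-o(1)$. Hence, on $\Omega$,
$$\mathrm{Crt}_N(E)\le e^{-NyE_0+o(N)}\mathcal Z_N(y).$$
Letting $y\downarrow y_0$ bounds both the quenched and annealed exponents by $\Sigma(E_0)$. Monotonicity in $E$ gives the matching lower bounds. ∎

### Proof of Proposition 3

**(1)** For a monomial with coefficient 1 and degree at least 3, at $a=0$ we have $\pi_i<k_i^2<y_i^{-2}$. So $\sum\pi_i<y^{-2}$, and Step 1 above gives $y_0<1$. This also holds when the monomial involves only some of the species. A coefficient $\gamma^2$ divides $y_0$ by $|\gamma|$. For a quadratic monomial, (30) gives $k_1k_2\le1$ for every $y\ge0$, which is stability. Linear terms do not affect $y_0$.

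For a general mixture, put $L=L(a,y)$. Let $L^p$ be the corresponding vector for each nonlinear monomial. Then $L\le L^p$ on the species of that monomial, and
$$\frac{\lambda_s}{L_s^2}=(\partial_s\xi(1)-\partial_s\xi(a))\Big(\frac1{1-a_s}+\frac y{L_s}\Big)\ge\sum_{p:\,p_s>0}\frac{\lambda_s}{(L^p_s)^2}.$$
Adding the stability inequalities of the monomials shows that $L$ is stable.

**(2)** By (1), we can fix $y>y_0$ independently of $k$. Using $\Delta_s(u)\le L_s+y(1-u)$ gives $P(y)\ge\frac12\log k-C$. Testing with $\nu=\sqrt{\log k}\,\delta_0$ and $L=1/k$ gives $E_*\le C\sqrt{\log k}$. So $P(y)>yE_*$ for large $k$.

The convex function $P(y)/y$ decreases to $E_*$. Its derivative is $-(\max\Gamma-\Gamma(1))/2$, by (2), which also gives
$$P'(y)=\int(\xi(1)-\xi)\,d\nu+L\cdot\nabla\xi(1)$$
at a minimizer, where $\xi$ now denotes the enlarged mixture. To bound $P'(y)$, test $P(y+1)$ with $\nu=(y+1)\delta_0$ and $L=1/k$. This gives $P(y+1)\le\frac12\log k+C$, so
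$$E_0\le P'(y)\le P(y+1)-P(y)\le C.$$
On the other hand, $E_*\to\infty$ as $k\to\infty$, by Sudakov's inequality. Hence $E_0<E_*$ for large $k$.

**(3)** Here $y_0<1$. For $\nu=y\delta_0$ and $L=L(0,y)$,
$$\Gamma(a)=a^3+a^k+y^{-2}\big(\vartheta a+\log(1-\vartheta a)\big),\qquad\vartheta=\frac y{L+y}\to1\quad(k\to\infty).$$
On $(0,1)$ we have
$$a^3+a+\log(1-a)\le-a^2\big(\tfrac12-\tfrac23a+\tfrac14a^2\big)<0.$$
Near $a=1$ the logarithm dominates $a^k$. So for $y=1$ and large $k$, $\Gamma\le0$ and $P(1)=A(1)$.

For $y=2$, $\Gamma(1/2)\ge\frac18-\frac14(\log2-\frac12)>0$. So $P(2)<A(2)$.

Let $E=A'(2)=4+(k+3)L\le9/2$. By convexity,
$$E_0\le P(2)-P(1)<A(2)-A(1)\le E,$$
and $E<E_*$ for large $k$. By (13) and differentiability of $A$, the annealed complexity at $E$ equals $A(2)-2E$. This exceeds $P(2)-2E\ge\Sigma(E)$. ∎
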